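\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\bT{\mathbb T}
\newcommand\bB{\mathbb B}
\newcommand\bL{\mathbb L}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cX{\mathcal X}
\newcommand\cZ{\mathcal Z}
\newcommand\Xb{\overline X}
\newcommand\Tot{\operatorname{Tot}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Lie{\operatorname{Lie}}
\newcommand\RHom{\operatorname{RHom}}
\newcommand\wt{\operatorname{wt}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
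\newtheorem{cor}[equation]{Corollary}

\begin{document}

\title{Flips and flops of homogeneous bundles and derived equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abuaf's 5-fold flop comes from the two $\P^1$-bundle structures on the flag variety of $Sp(4)$. Any flag variety which is a fibre product of projective bundles in two ways gives a similar birational map. We prove that all flops of this kind induce derived equivalences, and that all flips induce derived embeddings. This covers flops which are not simple, and it proves the conjecture of Leung and Xie on generalized Grassmannian flips.
\end{abstract}

\maketitle

\section{Introduction and result}

Let $F=G/P$ be a flag variety of a complex semisimple group, and let $\ell_1,\dots,\ell_n$ be line bundles on it. Suppose that $F$ can be written in two ways as a fibre product of projective bundles
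$$F=\P(W_1^\pm)\times_{Y_\pm}\dots\times_{Y_\pm}\P(W_n^\pm)$$
over flag varieties $Y_+$ and $Y_-$, and that $\ell_j$ is the tautological subbundle of both $W_j^+$ and $W_j^-$. Let $r_j^\pm$ be the rank of $W_j^\pm$. We are interested in the total spaces
$$X_\pm=\Tot\big(W_1^\pm\oplus\dots\oplus W_n^\pm\longrightarrow Y_\pm\big)$$
and in their compactifications
$$\Xb_\pm=\P(\cO\oplus W_1^\pm)\times_{Y_\pm}\dots\times_{Y_\pm}\P(\cO\oplus W_n^\pm).$$

\begin{thm}\label{thm.main}
$X_+$ and $X_-$ are birational. If $r_j^+\geq r_j^-$ for all $j$, then there are fully faithful exact functors
$$D^b(X_+)\longrightarrow D^b(X_-)\qquad\text{and}\qquad D^b(\Xb_+)\longrightarrow D^b(\Xb_-).$$
If $r_j^+=r_j^-$ for all $j$, then these functors are equivalences.
\end{thm}

The two hypotheses say exactly that $K_{X_+}\leq K_{X_-}$, or that $K_{X_+}=K_{X_-}$, on a common resolution. So the theorem gives all the embeddings and equivalences that Bondal--Orlov \cite{BO} and Kawamata \cite{Kaw} predict for these maps. Their prediction for inequalities is false for general varieties \cite{ZZ}.

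Taking $G=Sp(4)$ and $n=1$ gives Abuaf's flop, where the equivalence is Segal's theorem \cite{Seg}. In general the flops with $n=1$ are the homogeneous simple flops of Kanemitsu \cite{Kan}. Equivalences have been found for standard and Mukai flops \cite{BO,Kaw,Nam} and for several further types \cite{Ued,Mor,DHKR,Xie,RX}, and Rampazzo and Zhang \cite{RZ} treat all simple flops of dimension at most 15. The flips with $n=1$ were classified by Leung and Xie, who found infinite families in types $A$, $B$ and $C$. They conjectured that an embedding always exists \cite[Conj.~2.13]{LX}, and verified it for the flag varieties $Fl(1,2;N)$ and for one flip of $Sp(6)$. Theorem \ref{thm.main} proves their conjecture.

For $n\geq2$ we get flops with several exceptional divisors, which lie outside these classifications. For example, let $G$ have type $A_{2n}$, $B_{2n}$, $C_{2n}$, $F_4$, $E_6$ or $E_8$. Its Dynkin diagram splits into two equally large sets of pairwise non-adjacent nodes. Number them $a_1,\dots,a_n$ and $b_1,\dots,b_n$ in any order, and take
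$$F=G/B,\qquad \ell_j=\cO(-\omega_{a_j}-\omega_{b_j}).$$
Then every $r_j^\pm$ is 2, and $X_\pm$ are derived equivalent Calabi--Yau varieties of dimension $\dim F+n$. One cannot in general reduce to $n=1$ by exchanging one pair of nodes at a time. For $Sp(8)$ with the pairs $(1,4)$ and $(3,2)$, either intermediate step contracts two adjacent nodes and gives a singular variety.

For the proof we place both categories inside the derived category of a Fano variety $Z$. We decompose $D^b(Z)$ according to the eigenvalues of quantum multiplication by $c_1(Z)$, and we get from one side to the other by varying the quantum parameter. Such decompositions were predicted by Dubrovin \cite{Dub} and Kontsevich; see \cite{SS,KS}, and see \cite{HL2} for their expected role in birational geometry. Most of our work goes into constructing them. We use the Seidel elements of \cite{Iri} to turn two equivariant parameters into new quantum parameters, in the spirit of \cite{Iri2}. When these are large, the eigenvalues lie on concentric circles which correspond to GIT walls, as in the toric picture of \cite{DKK,BDFKK}. There we can use windows \cite{Seg2,HL,BFK}, and a fundamental group argument gives the remaining parameters.

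\section{Proof}

\subsection{Birationality}\label{sect.bir}
Let
$$Z=\P(\cO\oplus\ell_1)\times_F\dots\times_F\P(\cO\oplus\ell_n),$$
and let $E_j$ and $H_j$ be the divisors at zero and infinity in the $j$th factor. The inclusions $\ell_j\subset W_j^\pm$ give maps $\pi_\pm:Z\to\Xb_\pm$. Each is the fibre product over $Y_\pm$ of the blow-ups of the $\P(\cO\oplus W_j^\pm)$ along their zero sections. The preimage of $X_\pm$ is $Z\setminus\bigcup H_j$ for both signs, so $X_+$ and $X_-$ are birational. Also
\begin{equation}\label{eq.K}
K_Z=\pi_\pm^*K_{\Xb_\pm}+\sum(r_j^\pm-1)E_j.
\end{equation}

If $r_j^\pm\geq2$, let $C_j^\pm\subset F=\bigcap E_i$ be a line in the $j$th factor of a fibre of $F\to Y_\pm$. These classes span a face of the simplicial Mori cone of $F$. We call our data \emph{irreducible} if they span the whole cone. In general this face defines a contraction $F\to G/P_0$, and all our varieties are homogeneous fibre bundles over $G/P_0$ whose fibres come from irreducible data. We assume irreducibility until the last step of Section \ref{sect.derived}.

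Then each $\ell_j^{-1}$ is nef, so the Mori cone of $Z$ is spanned by the $C_j^\pm$ and the lines $f_j$ in the fibres over $F$. The degrees of $-K_Z$ on these are $r_j^\pm-1$ and $2$, so $Z$ is Fano. The line bundle
\begin{equation}\label{eq.nef}
K_{\Xb_+}+\sum(r_j^++1)H_j
\end{equation}
is pulled back from $Y_+$, and by \eqref{eq.K} its degree on $C_j^-$ is $r_j^+-r_j^-$. Under our hypothesis it is nef on $Y_+$, hence globally generated. If the ranks are equal it is trivial, and $X_\pm$ are Calabi--Yau.

Let $\bT$ be the image in $\operatorname{Aut}(Z)$ of the product of $(\C^*)^n$ and a maximal torus of $G$, which we take to be simply connected. The tangent weights at a fixed point are some distinct roots from one positive system, together with $n$ independent weights along the fibres. So we have the following property.
\begin{itemize}
\item[$(*)$] There are finitely many fixed points, and at each one the tangent weights are primitive, pairwise linearly independent, and contained in an open half-space.
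\end{itemize}

\subsection{Derived equivalence}\label{sect.derived}
Let $S$ be a finite set with a function $u:S\to\C$. A \emph{path system} is a number $\phi\in\R$ together with disjoint paths from the points of $u(S)$ to infinity in the direction $e^{2\pi i\phi}$. We order the paths anticlockwise. A \emph{decomposition of $D^b(Z)$ over $S$} assigns to each path system a semi-orthogonal decomposition with pieces indexed by $S$, in this order, such that pieces with the same value of $u$ are mutually orthogonal. We require that isotopies, which may vary $\phi$, change nothing, and that moving a path across its neighbour acts by mutation. Mutations satisfy the braid relations \cite{BK}, so it is enough to give the pieces for one path system. Adding 1 to $\phi$ acts by the inverse Serre functor.

A decomposition determines one for every small perturbation of $u$, using parallel copies of a path when values separate. A \emph{family} of decompositions is one which is locally constant in this sense. We can transport a decomposition along any motion of $u$ without collisions. A \emph{cluster} is the set of points whose values lie in some disc. If their paths leave the disc together then their pieces generate a subcategory, the \emph{block} of the cluster. We will also use the following standard fact.
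\begin{itemize}
\item[$(\dagger)$] Mutating one piece through a second is the same as mutating it the other way through all the remaining pieces, twisting by $K^{\pm1}$ when it passes the end.
\end{itemize}

The next result is proved in Sections \ref{sect.cover}--\ref{sect.lines}.

\begin{prop}\label{prop.spec}
Let $Z$ be a Fano manifold with a torus action satisfying $(*)$. For $t\in\Pic(Z)\otimes\C$, consider the set of eigenvalues of small quantum multiplication by $c_1(Z)$ at $q=e^{-2\pi it}$. There are decompositions $\cD_t$ of $D^b(Z)$ over these sets, with non-zero pieces, such that:
\begin{enumerate}
\item[(a)] for $t'$ near $t$, the pieces of $\cD_t$ are the corresponding blocks of $\cD_{t'}$;
\item[(b)] $\cD_{t+L}=\cD_t\otimes L$ for all $L\in\Pic(Z)$.
\end{enumerate}
\end{prop}

We now deduce Theorem \ref{thm.main}, using three lemmas from Section \ref{sect.calc}.

\emph{Step 1: finding the two sides.} Fix a sign and drop it from the notation, and ignore the factors with $r_j=1$. Put $q_j=q^{C_j}$. Take $|q_1|\gg|q_2|\gg\dots$, take the parameters for all other extremal rays much smaller still, and let $\Re t$ be arbitrary. Write $r=r_1$ and $E=E_1$. By Lemma \ref{lem.QH} the eigenvalues form $r$ clusters, one at the origin and $r-1$ on a circle. Moving $t$ to $t+L$ rotates the circle clockwise by $L\cdot C_1$ steps.

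If $r\geq3$, then by (b) the outer blocks for radial paths are $\cB\otimes\cO(-bE)$, with $b\in\Z$, for some $\cB$. Any $r-1$ consecutive ones are semi-orthogonal. In particular the equation of $E$ acts as zero on $\cB$, so $\cB$ is supported on $E$. If $r=2$ there are two blocks, both invariant under line bundles pulled back from the blow-down $Z'$ of $E$. By Lemma \ref{lem.KO} one of them is supported on $E$. We call it $\cB$, and regard the other cluster as the central one.

Forgetting the first factor makes $Z$ a fibre bundle with fibre $\operatorname{Bl}_0\P^r$. By (b) the blocks are linear over its base, so they can be restricted to fibres \cite{Kuz}. On each fibre $\cB$ is either zero or generated by one sheaf $\cO_E(b)$. For $r\geq3$ this is Lemma \ref{lem.unique}. For $r=2$ it is Pirozhkov's theorem that a non-zero admissible subcategory supported on a $(-1)$-curve in a surface is generated by a line bundle on that curve \cite{Pir}. Each of the conditions `$\cB=0$' and `$\cO_E(b)\in\cB$' is open on the base, because projection functors commute with base change. So a single $b$ works everywhere.

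Hence the outer blocks are the exceptional components in Orlov's blow-up formula \cite{Or1}, and the central block is the pull-back of $D^b(Z')$ twisted by a multiple of $E$. These identifications with $D^b(Z')$ are compatible with twisting, and with mutation through the outer blocks. So the central cluster gives decompositions of $D^b(Z')$ which again satisfy (b), and we can repeat the argument with $q_2$. We end up with a cluster whose block, for a suitable path, is
$$\cA_\pm=\pi_\pm^*D^b(\Xb_\pm)\otimes(\text{a line bundle}).$$

\emph{Step 2: moving between them.} Set all $q^{f_j}=0$. The remaining parameters form a torus, and the number of eigenvalues is constant on a dense Zariski-open subset of it. Choose a path in this subset from a point of the kind used in Step 1 for the sign $+$ to one for the sign $-$. Now make the $q^{f_j}$ non-zero but very small, so that each eigenvalue becomes a small cluster. By (a) the blocks of these clusters change by mutations along the path. By (b) they are invariant under each $\cO(H_j)$, since translation along $H_j$ only rotates $q^{f_j}$.

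At the start of the path, some of these blocks form a semi-orthogonal decomposition of $\cA_+$. Since \eqref{eq.nef} is globally generated, Lemma \ref{lem.KO} shows that $\cA_+$ is a single block. It contains $\cO_x$ for every $x\notin\bigcup E_j$. The Serre functor only shifts $\cO_x$, so this object is orthogonal to the other blocks on both sides, and mutations do not move it. At the end of the path we therefore have a block which is equivalent to $\cA_+$ and contains $\cO_x$. But $\cO_x\in\cA_-$, so this block is one of those making up $\cA_-$. This gives our embedding $D^b(\Xb_+)\to D^b(\Xb_-)$. If the ranks are equal then $\cA_-$ is also a single block, and we have an equivalence.

\emph{Step 3: the remaining cases.} For reducible data we have a Zariski-locally trivial bundle $Z\to G/P_0$ with connected structure group. In a smooth projective family, the linear semi-orthogonal decompositions form a sheaf which is represented by an \'etale algebraic space over the base \cite{BOR}. So each semi-orthogonal decomposition on the fibre is preserved by $P_0$ and spreads out to a linear one on $Z$. This is compatible with mutations, so the same sequence of mutations works on $Z$.

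Finally, the mutation functors and their adjoints are built from projections onto pieces which are invariant under the $\cO(H_j)$. These projections commute with multiplication by the equation of $H_j$, so they preserve the objects supported on $\bigcup H_j$. Our functor and its adjoint therefore descend to the quotients $D^b(X_\pm)$. The unit of the adjunction remains an isomorphism, and so does the counit when the ranks are equal. This proves Theorem \ref{thm.main}.

\subsection{Three calculations}\label{sect.calc}

\begin{lem}\label{lem.QH}
In the notation of Step 1, set to zero all parameters except the $q_j$. Then the eigenvalues of $c_1(Z)$ are exactly the sums $\sum(r_j-1)\epsilon_j$, where $\epsilon_j=0$ or $\epsilon_j^{r_j-1}=-q_j$.
\end{lem}
\begin{proof}
Only curves contracted by $\pi$ contribute. So classes of positive degree on $\Xb$ act classically, and generate a nilpotent ideal $I$. Modulo $I$ we have $c_1=-\sum(r_j-1)E_j$, and the classical power $E_j^{r_j}$ vanishes.

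A curve class which contributes to multiplication by $E_j$ must involve $C_j$, so it has degree at least $r_j-1$. No contracted curve passes through a general point, so no quantum correction is a multiple of 1. Hence the quantum powers of $E_j$ are classical below the $r_j$th, and in the $r_j$th only $C_j$ contributes. The lines in this class are unobstructed, and there is one through any two points in a fibre of $E_j$. This gives $E_j^{*r_j}=(-1)^{r_j}q_jE_j$ modulo $I$. There are no further relations among the $E_j$, since the monomials with exponents less than $r_j$ are independent on the fibre $\prod\P^{r_j-1}$ of $\pi$. Now put $\epsilon_j=-E_j$.
\end{proof}

The next argument is due to Kawatani and Okawa \cite{KO}.

\begin{lem}\label{lem.KO}
Let $X$ be smooth, projective and connected. Suppose that $D^b(X)=\langle\cA,\cB\rangle$ and that both pieces are invariant under a line bundle $L$. Then one of them is supported on the base locus of $K_X\otimes L$.
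\end{lem}
\begin{proof}
Take a section of $K_X\otimes L$ which is non-zero at $x$, and consider the decomposition triangle $B\to\cO_x\to A\to B[1]$. The composite $A\to B\otimes K_X\otimes L[1]$ vanishes by Serre duality, so the triangle splits near $x$. Thus $\cO_x$ is a summand of $A$ or of $B$. It lies in one piece, so $x$ is not in the support of the other. The two supports are closed, they cover $X$, and they are disjoint on the connected complement of the base locus.
\end{proof}

Now let $\mathsf H$ be the product of $\C^*$ and a finite abelian group, and write $\wt\chi$ for the weight of a character on $\C^*$. Let $N_+$ and $N_-$ be representations with positive and negative weights, whose sums are $\eta_+$ and $-\eta_-$. Put $k=\eta_+-\eta_-$ and
$$\cP=[(N_+\setminus0)/\mathsf H]\ \subset\ [(N_+\setminus0)\times N_-/\mathsf H].$$

\begin{lem}\label{lem.unique}
Suppose that $\eta_+>2\eta_-$. Let $B$ be an object supported on $\cP$ such that $\RHom(B\otimes\chi,B)=0$ whenever $0<\wt\chi<k$. Then $B$ is a sum of shifts of sheaves $\cO_\cP\otimes\chi$, with all the $\chi$ of the same weight.
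\end{lem}
\begin{proof}
Let $i$ be the inclusion of $\cP$ and let $p$ be the projection onto it. Since $\eta_-<k$, each coordinate on $N_-$ acts as zero on $B$. By the Koszul complex $B$ is a summand of $i_*i^*B$. Now $p_*$ is conservative and $p_*i_*$ is the identity, so $i_*$ preserves indecomposables. Hence $B=i_*A$ for some $A$, and $A$ satisfies the same vanishing.

The characters with weights in any $\eta_+$ consecutive integers form a full exceptional collection on $\cP$. So the vanishing says that $A^\vee\otimes A$ is generated by those with weights in $[-\eta_-,0]$. It is self-dual, so it is also generated by those with weights in $[0,\eta_-]$. Both ranges fit into one exceptional collection, so only weight zero occurs. Therefore $A^\vee\otimes A$ is a sum of shifts of $\cO$ on the cover $[(N_+\setminus0)/\C^*]$. On that cover $\operatorname{Ext}^\bullet(A,A)$ is the full endomorphism algebra of any fibre of $A$, and its idempotents split $A$ into shifts of a single line bundle. The claim follows.
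\end{proof}

\subsection{The spectral cover}\label{sect.cover}
From now on $Z$ is any Fano $d$-fold satisfying $(*)$. Each fixed point $w$ is the source of a one-parameter subgroup, so it has an invariant neighbourhood isomorphic to $T_wZ$. For the same reason the weights $c|_w$ of $c=c_1^\bT(Z)$ are distinct vertices of a polytope. Each tangent weight $\alpha$ at $w$ is tangent to an invariant rational curve $C$, an \emph{edge}, which joins $w$ to another fixed point $w'$. For an equivariant line bundle we have
\begin{equation}\label{eq.edge}
L|_w-L|_{w'}=(L\cdot C)\,\alpha .
\end{equation}

Let $\Lambda$ be the spectrum of the small equivariant quantum cohomology of $Z$. It is finite and flat over the space of $(q,\lambda)$, where $q\in\Pic(Z)\otimes\C^*$ and $\lambda\in\Lie\bT$, and $c$ is a function on it. Suppose that $\lambda=\nu\lambda'$, with $\nu\to\infty$ and $\lambda'$ close to some $\lambda_0$, and that $q^C$ stays bounded for each curve $C$. As $Z$ is Fano, rescaling by $\nu$ turns this into the classical limit $q\to0$. So by localization $\Lambda$ splits into parts indexed by the components of the fixed locus of $\lambda_0$. On the part containing $w$ we have $c=c|_w(\lambda)+o(\nu)$ as $\lambda'\to\lambda_0$. An isolated fixed point gives one sheet, and an edge gives a double cover.

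For a lattice vector $D$ and $x\in\C^*$ we write $x^D$ for $D\otimes x$. The symbol $\approx$ means that the ratio of the two sides is close to 1.

\begin{lem}\label{lem.seidel}
There is a morphism $\sigma:\Lambda\to\Pic^\bT(Z)\otimes\C^*$ lifting $q$, such that on the sheet of an isolated fixed point $w$ we have
$$\sigma|_w\approx\prod_\alpha\alpha(\lambda)^\alpha\qquad\text{and, for fixed $q$,}\qquad dc=\langle\lambda,d\log\sigma\rangle .$$
Here $\alpha$ runs over the tangent weights at $w$.
\end{lem}
\begin{proof}
Let $\partial q^C=(c_1\cdot C)q^C$, and let $\Omega=1+O(q)$ be the fundamental solution, so that $\hbar\partial+c\,*=\Omega^{-1}(\hbar\partial+c\,\cup)\Omega$. We use the shift operators of \cite[3.13--3.16]{Iri}. For a cocharacter $\xi$ the shift operator is
$$\Omega^{-1}\circ\operatorname{diag}\big(q^{d_w}\Delta_w\,e^{-\hbar\partial_\xi}\big)\circ\Omega ,$$
where $\partial_\xi$ differentiates in $\lambda$, $\Delta_w=\prod\alpha^{\alpha(\xi)}$ at $\hbar=0$, and $d_{w'}-d_w=\alpha(\xi)C$ along an edge. These operators are homogeneous and polynomial in $\lambda$ and $\hbar$. They commute with the quantum connection, and they are multiplicative in $\xi$ up to the monomials in $q$ dictated by this formula. At $\hbar=0$ they give units on $\Lambda$, the Seidel elements. We define $\langle\sigma|_w,\xi\rangle$ to be $q^{-d_w}$ times the Seidel element. By \eqref{eq.edge} this defines the same $\sigma$ for every $w$.

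We can find $\Upsilon=1+O(q)$ and $V_w=O(q)$, order by order, such that
$$\Upsilon^{-1}(\hbar\partial+c\,*)\Upsilon=\hbar\partial+\operatorname{diag}(c|_w+\partial V_w).$$
The denominators have the form $c|_w-c|_v+a\hbar$ with $v\neq w$, so they are non-zero at $\hbar=0$. By uniqueness $\Omega^{-1}=\Upsilon e^{-V/\hbar}$. Substituting and setting $\hbar=0$ gives the expansions on the sheet $w$:
$$c=c|_w+\partial V_w,\qquad \sigma|_w=\exp(-d_\lambda V_w)\prod\alpha^\alpha .$$
These functions are monomials in $q$ times functions holomorphic at the classical limit, so the expansions converge and the first claim follows. Also $V_w$ is homogeneous of degree 1, so $\partial V_w=V_w-\langle\lambda,d_\lambda V_w\rangle$. Differentiating gives the second claim.
\end{proof}

Choose a homomorphism $T=(\C^*)^2\to\bT$, and let $M=\Z e_1\oplus\Z e_2$ be the character lattice of $T$. We take the two cocharacters in opposite chambers, so that every tangent weight becomes $\pm(a,-b)$ with $a,b>0$. We also take them generic. Then the weights at each fixed point stay pairwise independent, no three of the points $c|_w\in M$ are collinear, and no two of them share a coordinate.

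Let $m$ be a large odd number, and let $T$ act on $\C^2$ with weights $me_1$ and $me_2$. Put $\Gamma=\mu_m^2\subset T$, so that $\cZ=[Z/\Gamma]$ is open in $[Z\times\C^2/T]$. Let $\Pi=\Pic^T(Z)$, and let $\kappa\in\Pi$ be the anticanonical class of $Z\times\C^2$. The torus $\bB=\Pi\otimes\C^*$ has coordinates $(q,Q_1,Q_2)$, and we write its points as $e^{-2\pi it}$ with $t\in\Pi\otimes\C$.

Let $S$ be the pull-back of $\Lambda$ to $\{\lambda_1\lambda_2\neq0\}\subset\Lie T$. Define a map $S\to\bB$ and a function $u$ by
$$e^{-2\pi it}=\sigma\cdot(m\lambda_1)^{me_1}(m\lambda_2)^{me_2},\qquad u=c+m\lambda_1+m\lambda_2 .$$
The coordinates of $\sigma^{\pm1}$ grow at most polynomially in $\lambda$ and $q^{\pm1}$, with exponents independent of $m$. So for large $m$, and $q$ in a compact set, $Q$ is bounded exactly when $\lambda$ is bounded, and in that case $Q_j\to0$ exactly when $\lambda_j\to0$. In particular $S\to\bB$ is finite. If $D_0,\dots,D_{d+1}\in M$ are the weights of $T_wZ\oplus\C^2$, then on the sheet $w$ we have
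\begin{equation}\label{eq.asymp}
e^{-2\pi it|_w}\approx\prod x_j^{D_j}\qquad\text{and}\qquad u=\sum x_j+o(|\lambda|),\qquad\text{where } x_j=D_j(\lambda).
\end{equation}

Let $\bB^\circ\subset\bB$ be the dense Zariski-open set where $S$ is unramified and the number of values of $u$ is maximal. We call a family of decompositions over the fibres $S_t$ \emph{equivariant} if translating $t$ by $L\in\Pi$ acts as $\otimes L$. Equivariant families are the sections of a local system of sets on $\bB^\circ$.

\begin{prop}\label{prop.equiv}
There is an equivariant family of decompositions of $D^b(\cZ)$ over $\bB^\circ$, with non-zero pieces.
\end{prop}

This implies Proposition \ref{prop.spec}. Indeed, let $q$ vary near a given value and let $Q\to0$. The values of $u$ form clusters around the eigenvalues of $c_1$. None is empty, because a finite map from a space of pure dimension 2 to $\C^2$ is open. The parameters $t$ in question form a connected set, so the blocks are constant. By equivariance they are invariant under the characters of $\Gamma$. Hence their pull-backs to $Z$ are still semi-orthogonal, and they split-generate a semi-orthogonal decomposition of $D^b(Z)$. This is compatible with mutations, and (a) and (b) follow.

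\subsection{Crossing walls}\label{sect.walls}
A class $\theta\in\Pi_\R$ which is ample on $Z$ defines a GIT quotient stack of $Z\times\C^2$ by $T$. A point $(z,p)$ is semistable exactly when
\begin{equation}\label{eq.ss}
0\in\operatorname{conv}\big\{\theta|_v\ :\ v\in\overline{\bT z}\text{ fixed}\big\}-\sum_{p_j\neq0}\R_{\geq0}\,e_j .
\end{equation}
So there is a wall $\{0\in[\theta|_w,\theta|_{w'}]\}$ for each edge, and there are two walls $\{\theta|_w\in\R_{\geq0}e_j\}$ for each fixed point. The walls end at the \emph{vertices} $\{\theta|_w=0\}$.

The walls ending at $w$ correspond to the weights $D_j$. Take the one for $D_0$, renumbering if necessary. Its local model is the one in Section \ref{sect.calc}, where $\mathsf H=\ker D_0$ and $N_+\oplus N_-$ has weights $D_1,\dots,D_{d+1}$. By our choice of signs we can orient $\wt$ so that $\wt e_1,\wt e_2\geq0$. Then $\eta_-$ is independent of $m$, so $\eta_+>2\eta_-$ and $k=\wt(\kappa|_w)>0$ for large $m$. Our choice of $T$ also ensures the following.
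\begin{itemize}
\item[$(**)$] If $\wt(\theta|_v)=\wt(\theta|_w)$ for all $\theta$, then $v$ is an end of this wall.
\end{itemize}

Let $\cX$ and $\cX'$ be the quotients on the positive and negative sides of the wall. The window theorem \cite{HL,BFK} gives
$$D^b(\cX)=\big\langle\Phi_bD^b(\cX'),\ \cB_b,\dots,\cB_{b+k-1}\big\rangle$$
for every $b\in\Z$. Here $\Phi_b$ extends an object across the wall with weights in $[b,b+\eta_-)$, and $\cB_b$ is generated by the mutually orthogonal exceptional sheaves $\cO_\cP\otimes\chi$ with $\wt\chi=b$. Mutation through $\cB_b$ turns $\Phi_b$ into $\Phi_{b+1}$. Twisting and dualizing commute with these functors, up to changing $b$.

The \emph{ray} of $t$ is $\theta(s)=s\kappa-2\pi\Im t$, with $s$ decreasing from $+\infty$. It starts in the chamber whose quotient is $\cZ$. We will use two kinds of region, in which $\Re t$ is arbitrary.
\begin{itemize}
\item[(I)] $q$ and $Q_1Q_2$ stay in compact sets, and $|Q_1|$ is large.
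\item[(II)] $-2\pi\Im t$ is within a bounded distance of the line $R\vartheta+\R(e_1-e_2)$, and $R$ is large. Here $\vartheta$ is a generic class, ample on $Z$, from which a large multiple of $e_1+e_2$ has been subtracted.
\end{itemize}
In both regions $\lambda$ is large at every point of $S_t$, and the ray reaches the empty chamber. Call $t$ \emph{clear} if its ray crosses the walls far from each other and far from the vertices. All of (I) is clear, since the first coordinates of the $\kappa|_w$ are distinct. Region (II) is clear outside finitely many strips of bounded width, where the ray passes vertices or points at which walls cross. By $(**)$ and the genericity of $\vartheta$, the only walls through such a vertex are those which end there.

Next we find the points of $S_t$. If a point lies on the sheet $w$ and no $D_j(\lambda)/|\lambda|$ is small, then by \eqref{eq.asymp} $\theta(\log|\lambda|)$ is within a bounded distance of the vertex $w$. Every other point lies in the \emph{neck} of some wall. This means that $\lambda$ is in a narrow cone around the line $D_0=0$, and that we are on the sheet or double cover belonging to that wall.

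We claim that the first formula in \eqref{eq.asymp} holds on the whole neck, for a suitable coordinate $x_0$. This only needs proof for an edge $C$, where $D_0=\alpha$. Choose a cocharacter $\xi$ of $\bT$ with $\alpha(\xi)=1$, and put
$$x_0=\Big\langle\sigma|_w\prod_{\beta\neq\alpha}\beta(\lambda)^{-\beta},\ \xi\Big\rangle .$$
Slice the cone by transverse discs. Over each disc we have a double cover with two boundary circles, on the sheets $w$ and $w'$. The weights at $w'$ are $-\alpha$ and $\beta-n_\beta\alpha$, where the $n_\beta$ are the degrees of the normal bundle of $C$. So for cocharacters annihilated by $\alpha$, Lemma \ref{lem.seidel} gives the same approximation on both circles. By the maximum principle
$$\sigma|_w\approx x_0^{\alpha}\prod_{\beta\neq\alpha}\beta(\lambda)^\beta$$
on the whole neck. If $x_0'$ is defined in the same way from $w'$, then \eqref{eq.edge} gives
\begin{equation}\label{eq.neck}
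x_0\,x_0'\prod\beta(\lambda)^{n_\beta}\approx q^C .
\end{equation}
On the first circle $x_0\approx\alpha(\lambda)$. On the second, by \eqref{eq.neck}, it is much smaller and winds once in the opposite direction. It has no zeros, so by the argument principle it maps the double cover isomorphically onto an annulus. This proves the claim.

On the neck we also have $x_j\approx u\wt(D_j)/k$ for $j\geq1$. So for fixed $q$ the map $(u,x_0)\mapsto Q$ is a small perturbation of a monomial covering. For clear $t$, it follows that each wall crossed by the ray contributes $k$ small clusters. They are evenly spaced on a circle of radius comparable to $e^s$, where $s$ is the crossing time, and there are no other points. For such a point $p$, with $\arg u(p)=2\pi\phi$, define
\begin{equation}\label{eq.chi}
\chi(p,\phi)=t|_w+\frac1{2\pi i}\sum_jD_j\log x_j\ \in\ M/\Z D_0 ,
\end{equation}
rounding to the nearest lattice point. For $j\geq1$ we take $\arg x_j$ close to $2\pi\phi$ if $\wt D_j>0$, and close to $2\pi\phi+\pi$ otherwise. This is a bijection from pairs $(p,\phi)$ to characters of $\mathsf H$, and $\wt\chi$ increases by 1 from each cluster to the next. By \eqref{eq.edge} and \eqref{eq.neck}, both ends of an edge give the same $\chi$.

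We can now define the \emph{standard} decomposition for clear $t$. To a point on the outermost circle, with the radial path in direction $\phi$, we assign $\cO_\cP\otimes\chi(p,\phi)$. To the cluster inside that circle, with a radial path passing between the weights $b-1$ and $b$, we assign $\Phi_bD^b(\cX')$. We then decompose $D^b(\cX')$ in the same way using the next circle, and so on. By the window theorem this is an equivariant family.

This family extends over the points where walls cross. There the unstable loci of the different walls are disjoint. So their sheaves are mutually orthogonal and their functors $\Phi_b$ can be composed in any order, and the same formulas apply while the circles pass through each other.

\subsection{Crossing vertices}\label{sect.vertices}
Let $\bL=\{t_0+\zeta(e_1-e_2)\}$ be a general complex line in region (II). Consider the strip of $\bL$ where the ray passes the vertex $w$, and let $\cX$ and $\cX'$ now be the quotients just before and just after this vertex. Recentre $\zeta$, rescale $u$, and let $R\to\infty$. The points belonging to earlier walls go to infinity, and those belonging to later walls form an \emph{inner cluster} which shrinks to zero. By \eqref{eq.asymp} the limit is
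$$S^w_\zeta=\Big\{\lambda\ :\ \prod D_j(\lambda)^{D_j}=e^{-2\pi i\zeta(e_1-e_2)}\Big\}\ \sqcup\ \{0\},\qquad u=\kappa|_w(\lambda).$$
For $\Im\zeta\ll0$ and for $\Im\zeta\gg0$, the walls on one side of the vertex give a standard decomposition of $D^b(\cX)$ over $S^w_\zeta$, in which the point $0$ carries $D^b(\cX')$. We call $w$ \emph{good} if these two belong to a single family, defined for all $\zeta$ at which no values collide.

Goodness depends only on the weights $D_j$. Indeed all the exceptional objects involved are supported on the locus attracted to $(w,0)$, which lies in the chart $T_wZ\times\C^2$. By $(\dagger)$ their mutations can be computed in that chart, and they determine the remaining piece. In Section \ref{sect.lines} we show that every fixed point is good.

\begin{lem}\label{lem.vertex}
Suppose that $w$ is good and $R$ is large. Then the standard decompositions of $D^b(\cX)$ on the two sides of the strip, with the inner cluster taken as one block, extend to a family over the strip minus the branch points. Transport in this family matches the two identifications of the inner block with $D^b(\cX')$.
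\end{lem}
\begin{proof}
\emph{Collisions in the limit.} By Lemma \ref{lem.seidel} we have $du=f\,d\zeta$ with $f=-2\pi i(\lambda_1-\lambda_2)$, both before and after taking the limit. In the limit $u$ and $f$ are linear coordinates on the $\lambda$-plane. So if several points of $S^w_{\zeta_0}$ have the same value of $u$, then they separate with distinct velocities. A loop around $\zeta_0$ acts on their blocks by a full twist, that is, by the Serre functor of the category they generate, or its inverse. Goodness says that each block is preserved, so these blocks are mutually orthogonal.

The branch points of $S^w$ are simple. To see this, note that the logarithmic Jacobian of $\prod D_j(\lambda)^{D_j}$ is $\det\sum D_j\otimes D_j/D_j(\lambda)$. Multiplying by $m^{-2}\lambda_1\lambda_2\prod\alpha(\lambda)$ gives a form of degree $d$ which tends to $\prod\alpha(\lambda)$ as $m\to\infty$, so it has distinct roots. At a branch point $du=0$, so $df\neq0$. Hence the two values which meet there satisfy $(u_1-u_2)^2=(\zeta-\zeta_0)^3\cdot(\text{unit})$.

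\emph{Perturbation.} Everything is periodic in $\Re\zeta$. So outside small discs around the collisions, the configuration for large $R$ is isotopic to the limit. Inside such a disc, orthogonality lets us treat each point of $S^w_{\zeta_0}$ separately, and only a branch point needs attention. It persists as a simple branch point. Since $du=f\,d\zeta$, the function $(u_1-u_2)^2$ still vanishes there to order at least 3, and by Rouch\'e's theorem it has no other zeros in the disc. So the braid around it is the same as in the limit, and it acts trivially. This gives the family.

\emph{The inner block.} Small loops mutate this block only through objects orthogonal to it. So transport across the strip defines an autoequivalence $\Psi$ of $D^b(\cX')$ which is independent of the path. We must show that it is the identity, and we may assume that $\cX'$ is not empty.

In the definition of $S^w$ we can replace $\zeta(e_1-e_2)$ by any element of $M\otimes\C$, since translation along $\kappa|_w$ only rescales $u$. Translating a path by $L|_w$ tensors the whole sequence of mutations by $L$. Hence $\Psi(A\otimes L)\cong\Psi(A)\otimes L$ for $L\in\Pi$.

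Also $\Psi$ is the identity away from the locus in $\cX'$ attracted to the vertex, and this locus has codimension at least 2. Otherwise there would be a cocharacter which is negative on $\kappa|_w$ and positive on all but one of the $D_j$. That one must be $me_1$ or $me_2$, and then all the tangent weights at $w$ lie in the same quadrant. But then all the $D_j$ lie in an open half-plane, and $\cX'$ is empty.

Put $A=\Psi(\cO)$. Then $\RHom(A,A\otimes L)\cong\operatorname{R\Gamma}(L)$ for all $L\in\Pi$. The unit map $\cO\to A^\vee\otimes A$ is generically an isomorphism, so it is injective on sections after twisting by $L$. Comparing dimensions for all sufficiently positive $L$ shows that it is an isomorphism. So $A$ is a line bundle, and it is trivial by the codimension bound. Thus $\Psi$ is the identity on the line bundles in $\Pi$ and on the maps between them. Sums of these form an ample sequence, so $\Psi$ is isomorphic to the identity \cite[Prop.~2.16]{Or2}.
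\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.equiv}, given that every fixed point is good]
In each strip we apply Lemma \ref{lem.vertex} and Section \ref{sect.walls}, working from the outermost points inwards. We get a family over the part of $\bL$ lying above $\bB^\circ$, which is standard at clear parameters. It is equivariant for $e_1-e_2$, since this is true at one end.

The lines parallel to $\bL$ cover the fibres of a homomorphism $\bB\to\bB/\C^*$. Over a dense Zariski-open subset of the base, $\bB^\circ$ is a fibre bundle with connected fibres. Any loop in that subset lifts to a loop in a region of type (I). So $\pi_1(\bB^\circ)$ is generated by loops in the image of $\bL$ and loops in regions of type (I). We have sections of our local system along both kinds of loop, and they agree at the end of $\bL$. Hence they extend to $\bB^\circ$.
\end{proof}

\subsection{Products of projective lines}\label{sect.lines}
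It remains to show that $w$ is good. We do this by finding the same weights on a variety where the family can be built in another way.

Let the tangent weights at $w$ be $\pm\alpha_i$, where $\alpha_i=(a_i,-b_i)$. We replace $Z$ by $(\P^1)^d$, with $T$ acting on the $i$th factor through $\alpha_i$. This has a fixed point with the given weights. It satisfies $(**)$, because the degrees of $\theta$ on the factors vary independently. So everything we said about region (II) applies to it. There are only finitely many of these models, and we take $m$ large enough for all of them. For a suitable choice of the coordinates $Q_j$, the set $S_t$ is the critical locus of
$$u=\sum(x_i+y_i)+m\lambda_1+m\lambda_2$$
on the variety
$$x_iy_i=q_i,\qquad (m\lambda_1)^m=Q_1\prod y_i^{a_i},\qquad (m\lambda_2)^m=Q_2\prod x_i^{b_i}.$$
Here $x_i$ and $y_i$ are the classes of the two invariant divisors in the $i$th factor, and the critical point equations are $x_i-y_i=\alpha_i(\lambda)$.

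Write $z_\rho$ for the variables $x_i,y_i,m\lambda_j$, and $L_\rho\in\Pi$ for the corresponding divisors. A point of $S_t$, with a choice of logarithms, determines a line bundle
\begin{equation}\label{eq.L}
t+\frac1{2\pi i}\sum L_\rho\log z_\rho\ \in\ \Pi ,
\end{equation}
and \eqref{eq.chi} is its restriction to a fixed point.

To control 2-torsion we enlarge $T$ and $\Gamma$ by a factor $\mu_2$, acting as $-1$ on every $\P^1$ and trivially on $\C^2$. This adds a sign character to $\Pi$ and $M$. We replace $S$ by the double cover on which \eqref{eq.L} is lifted to the enlarged $\Pi$, compatibly with changes of logarithms. We call a family \emph{self-dual} if complex conjugation, which sends $t$ to $-\bar t$ and $\phi$ to $-\phi$, acts on it by dualizing.

\begin{lem}\label{lem.exists}
For $(\P^1)^d$ there is an equivariant self-dual family over $\bB^\circ$ in which each piece is generated by an exceptional object.
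\end{lem}
\begin{proof}
First let $Q\to0$ with all $q_i\neq0$, so that $x_i=y_i=\pm\sqrt{q_i}$. Use straight paths in a general direction $\phi$. Assign to each point the line bundle \eqref{eq.L}, taking $\arg x_i=\arg y_i$ within $\pi$ of $2\pi\phi$. These bundles are the twists, by all characters of $\Gamma$, of a product of Beilinson collections. If two of them are ordered oppositely in two factors, or differ by a non-trivial character, then they are orthogonal. When $\phi$ passes the direction of $\pm\sqrt{q_i}$, they change by the mutation given by the Euler sequence on the $i$th factor. So we have a family for small $Q$, and by \eqref{eq.L} it is equivariant and self-dual.

Next we extend it near a general point of $\{Q=0,\ q_i=0\}$. There we have $2^{d-1}$ separate clusters, each with block $D^b([\P^1/\Gamma])$. This is the derived category of an acyclic quiver, so its exceptional objects are determined up to shift by their classes in $K_0$. For one cluster, eliminate the other $x$ variables by the implicit function theorem. Up to a constant, $u$ becomes a small perturbation of $x_i+y_i$ on an unramified cover of the annulus $\{x_iy_i=q_i,\ |x_i|,|y_i|\leq\delta\}$. Let $\Sigma$ be the preimage of the disc of radius $\delta/2$, and let $\Sigma_0$ be the fibre over a boundary point. The groups $H_1(\Sigma,\Sigma_0)$ form a local system over all $t$ in our neighbourhood, including those where values collide. It is trivial, since this set of $t$ is simply connected.

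Where $Q$ is very small, identify $H_1(\Sigma,\Sigma_0)$ with $K_0$ by matching the thimbles of the straight paths with our line bundles. Each thimble is an arc. By \eqref{eq.L}, two of them share one end for each of the coordinates of $\P^1$ which maps one bundle to the other. So the intersection form on vanishing cycles is the symmetrized Euler form. By the Picard--Lefschetz formula, every transported object then has the class of its thimble, up to sign. So it does not depend on the path of transport, and the family extends.

Finally put $q_i=g_i^2$, $Q_1=h_1^{m-\sum a_i}$ and $Q_2=h_2^{m-\sum b_i}$, which makes the equations homogeneous. Take a general line in $\C^{d+2}$ close to a general line in $\{h=0\}$. It lies in the union $U$ of the regions just treated. By Zariski's theorem its loops generate the fundamental group of the preimage of $\bB^\circ$ in $\C^{d+2}$. The loops with $Q$ small also surject onto $\pi_1(\bB)$. So $\pi_1(U\cap\bB^\circ)$ surjects onto $\pi_1(\bB^\circ)$, and the family extends uniquely. It keeps its symmetries, by uniqueness.
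\end{proof}

\begin{lem}\label{lem.standard}
After forgetting the action of $\mu_2$, this family is standard at the clear parameters of region (II).
\end{lem}
\begin{proof}
Consider the blocks of the clusters on the outermost circle, with radial paths. By equivariance $L\in\Pi$ moves them on by $\wt L$ steps, and any $k$ consecutive ones are semi-orthogonal. So the homogeneous coordinates belonging to $N_-$ act on them as zero. By \eqref{eq.ss} the common zero locus of these coordinates in $\cX$ is $\cP$. Now Lemma \ref{lem.unique} shows that the exceptional objects in each block are mutually orthogonal line bundles on $\cP$.

The group $\Pi$ acts transitively on the labels $\chi(p,\phi)$. So these objects are
$$\cO_\cP\otimes\big(\chi(p,\phi)+\varepsilon\big)$$
for a constant $\varepsilon\in\Pic\cP$. Because of the extra $\pi$ in the arguments in \eqref{eq.chi}, conjugation sends $\chi$ to $\det N_--\chi$. Dualizing has the same effect on $\cO_\cP\otimes\chi$, up to shift. Hence $2\varepsilon=0$.

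For an edge we have $\Pic\cP=(\Z^2\oplus\Z/2)/(\alpha_i,1)$. For the other walls we divide $\Z^2\oplus\Z/2$ by one or both of the $me_j$, and $m$ is odd. In each case the only non-trivial 2-torsion element is the sign character. So $\varepsilon$ disappears when we forget $\mu_2$.

The inner block is therefore $\Phi_bD^b(\cX')$. It inherits an equivariant self-dual family, and we repeat the argument with the next circle.
\end{proof}

So for $(\P^1)^d$ we have a family along $\bL$ which is standard on both sides of every strip. Consider the outermost vertex in a strip. Any path avoiding the collisions of the limit cover has the same braid as the actual configuration once $R$ is large. Hence that vertex is good. Lemma \ref{lem.vertex} then identifies the inner block with $D^b(\cX')$ throughout the strip, and we can go on to the next vertex. Thus every fixed point of $(\P^1)^d$ is good. Goodness depends only on the weights, so $w$ is good. This completes the proofs of Propositions \ref{prop.equiv} and \ref{prop.spec}, and of Theorem \ref{thm.main}.

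\section{A remark on other flips and flops}

When $n=1$, the result passes from our models to arbitrary ambient varieties.

\begin{cor}
Let $V_+$ and $V_-$ be smooth projective varieties with a common blow-up $V$, along smooth centres of codimensions $r^+\geq r^-\geq2$. Suppose that the two exceptional divisors are the same flag variety $F$ of Picard rank two, contracted along its two different projections. Then $D^b(V_+)$ embeds in $D^b(V_-)$, and they are equivalent if $r^+=r^-$.
\end{cor}
\begin{proof}
The normal bundle $\ell$ of $F$ gives irreducible data, and $\ell^{-1}$ is ample. Since $T_F$ is globally generated, Kodaira and Griffiths vanishing give $H^1(\ell^{-a})=H^1(T_F\otimes\ell^{-a})=0$ for $a>0$. By Grauert's criterion \cite{Gra}, the formal neighbourhoods of $F$ in $V$ and in $Z$ are isomorphic. So the two categories of objects supported on $F$ are equivalent \cite{Or3}.

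In Step 2, all blocks but one are orthogonal to every $\cO_x$ with $x\notin F$, so they are supported on $F$. They are saturated, so they are also admissible in $D^b(V)$. By $(\dagger)$ the mutations in Step 2 can be described using only these blocks and the Serre functor, so we can perform them in $D^b(V)$. At the start these blocks generate the complement of $D^b(V_+)$ in the blow-up formula. At the end some of them, or all of them if $r^+=r^-$, generate the complement of $D^b(V_-)$.
\end{proof}

Our varieties $\Xb_\pm$ are horospherical, and the natural next statement is that any two equivariantly K-equivalent smooth projective horospherical varieties are derived equivalent. We have not proved this. Our argument needs a Fano manifold which dominates both sides by blow-ups, and we have no such manifold in general. Also, unlike Segal's proof, it does not produce a common tilting bundle.

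\end{document}
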